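\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ccal}{\mathscr{C}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Rot}{\mathcal{R}}
\newcommand{\Modd}{\mathcal{M}_{\mathrm{odd}}}
\newcommand{\Meven}{\mathcal{M}_{\mathrm{even}}}
\newcommand{\fl}{(-\Delta)^{\gamma}}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}
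\numberwithin{equation}{section}

\title[Minimality of the fractional saddle solution]{Minimality of the saddle-shaped solution to the fractional Allen--Cahn equation in dimensions $2m\geq 8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the saddle-shaped solution to $\fl u=f(u)$ in $\R^{2m}$ is a global minimizer whenever $2m\geq 8$, for every $\gamma\in(0,1]$ and every odd bistable $f$ that is strictly concave in $(0,1)$. In fact, in any bounded domain it is the only solution with its own exterior values. The range of dimensions is optimal, since this solution is unstable for $2m\leq 6$. For $\gamma<1$, stability was known only for $2m\geq 14$, and minimality in no dimension.

As a consequence, we obtain counterexamples to the fractional De Giorgi conjecture in every dimension $n\geq 9$ and for every $\gamma\in(0,1)$. We also deduce that the Simons cone minimizes the fractional perimeter of any order in all even dimensions $2m\geq 8$.

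The proof rests on an inequality for the commutator of the heat semigroup with an explicit divergence-free vector field.
\end{abstract}

\maketitle

\section{Introduction}

We study the minimizing properties of saddle-shaped solutions to
\begin{equation}\label{Eq:AC}
\fl u=f(u)\quad\text{in }\R^n,
\end{equation}
where $\gamma\in(0,1]$ and $\fl$ is the operator with symbol $|\xi|^{2\gamma}$. For $\gamma<1$ it is given by
$$
\fl u(x)=c_{n,\gamma}\,\mathrm{P.V.}\int_{\R^n}\frac{u(x)-u(y)}{|x-y|^{n+2\gamma}}\d y .
$$
Our standing assumption is that $f\in C^{2,\alpha}([-1,1])$ for some $\alpha\in(0,1)$, and that
\begin{equation}\label{Eq:f}
f\text{ is odd},\qquad f(1)=0,\qquad f''<0\text{ in }(0,1).
\end{equation}
Thus $f>0$ in $(0,1)$ and $f'(\pm1)<0$. The model case is $f(u)=u-u^3$.

When $n=2m$ we write $x=(x',x'')\in\R^m\times\R^m$ and
$$
s:=|x'|,\qquad t:=|x''|,\qquad r:=|x|,\qquad x^*:=(x'',x').
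$$
The Simons cone $\ccal:=\{s=t\}$ is the boundary of $\ocal:=\{s>t\}$. We also set $\ocal_0:=\{s>t>0\}$. A function $\phi$ is \emph{doubly radial} if it depends only on $s$ and $t$. We call a function on $\R^{2m}$ \emph{even} if $\phi(x^*)=\phi(x)$, and \emph{odd} if $\phi(x^*)=-\phi(x)$.

\begin{definition}
A \emph{saddle-shaped solution} is a solution $u\colon\R^{2m}\to(-1,1)$ of \eqref{Eq:AC} that is doubly radial, odd, and positive in $\ocal$.
\end{definition}

To describe the energy, let $G(v):=\int_v^1f$ for $|v|\leq1$, and extend $G$ by zero to the rest of $\R$. For a bounded open set $\Omega\subset\R^n$, define
$$
\ecal(v,\Omega):=\frac{c_{n,\gamma}}{4}\iint_{\R^{2n}\setminus(\Omega^c)^2}\frac{|v(x)-v(y)|^2}{|x-y|^{n+2\gamma}}\d x\d y+\int_\Omega G(v)\d x,
$$
with the first term replaced by $\frac12\int_\Omega|\nabla v|^2$ if $\gamma=1$. Let $H^\gamma_\Omega$ be the space of functions in $H^\gamma(\R^n)$ vanishing a.e.\ outside $\Omega$, and put $\langle\xi,\zeta\rangle:=\int(-\Delta)^{\gamma/2}\xi\,(-\Delta)^{\gamma/2}\zeta$. A solution $u$ is a \emph{global minimizer} if $\ecal(u,\Omega)\leq\ecal(u+\xi,\Omega)$ for all such $\Omega$ and all $\xi\in H^\gamma_\Omega$. It is \emph{stable} if $\int f'(u)\xi^2\leq\langle\xi,\xi\rangle$ for all $\xi\in C^\infty_c(\R^n)$.

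We will also need the \emph{layer solution} $u_0$. It is the unique solution of \eqref{Eq:AC} in $\R$ with $u_0'>0$, $u_0(0)=0$ and $u_0(\pm\infty)=\pm1$, and it satisfies $u_0(-h)=-u_0(h)$; see \cite{CabreSire}.

The next statement gathers the earlier results on saddle-shaped solutions that hold for all $\gamma$ and $f$.

\begin{theorem}[\cite{CabreTerraI,CabreTerraII,Cabre,CabreSire,Cinti1,Cinti2,FS}]\label{Th:Known}
Let $\gamma\in(0,1]$, let $f$ satisfy \eqref{Eq:f}, and let $m\geq1$.
\begin{enumerate}[label=(\roman*)]
\item There is exactly one saddle-shaped solution $u$ in $\R^{2m}$.
\item $u_s+u_t>0$ and $u_t<0$ in $\ocal_0$.
\item $u(x)-u_0\big((s-t)/\sqrt2\big)\to0$ as $|x|\to\infty$.
\item $u$ is unstable if $2m\leq6$, and stable if $2m\geq14$.
\end{enumerate}
\end{theorem}

For $\gamma=1$ these results are due to Cabr\'e and Terra \cite{CabreTerraI,CabreTerraII} and Cabr\'e \cite{Cabre}, following earlier work in the plane. For $\gamma<1$, existence, asymptotics and instability in dimensions $4$ and $6$ are due to Cinti \cite{Cinti1,Cinti2}, and instability in the plane follows from \cite{CabreSire}. Uniqueness, (ii) in this form, and stability for $2m\geq14$ were proved by Felipe-Navarro and Sanz-Perela \cite{FS}. They left open the stability in dimensions $8$, $10$ and $12$, and the minimality in every dimension.

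Since then, both questions have been answered for the local equation $-\Delta u=u-u^3$. Liu, Wang and Wei \cite{LWWstab} proved stability in dimensions $8$, $10$ and $12$. Very recently, Lee and Sarnataro \cite{LS} proved minimality for $2m\geq8$, by means of refined asymptotics for the minimizers constructed in \cite{LWWmin}. To our knowledge, neither question had been answered for any $\gamma<1$. Our main result settles both.

\begin{theorem}\label{Th:Min}
Let $\gamma\in(0,1]$, let $f$ satisfy \eqref{Eq:f}, and let $u$ be the saddle-shaped solution in $\R^{2m}$, with $2m\geq8$. Let $\Omega\subset\R^{2m}$ be bounded and open.
\begin{enumerate}[label=(\roman*)]
\item If $|v|\leq1$, $v-u\in H^\gamma_\Omega$, and $\fl v=f(v)$ weakly in $\Omega$ (with test functions in $H^\gamma_\Omega$), then $v=u$.
\item $\ecal(u,\Omega)<\ecal(u+\xi,\Omega)$ for every $\xi\in H^\gamma_\Omega\setminus\{0\}$.
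\end{enumerate}
In particular, $u$ is a global minimizer.
\end{theorem}

No symmetry is required of $\Omega$, $v$ or $\xi$. The conclusion also holds for the energy of the extension problem used in \cite{FS}; see Remark~\ref{Rem:Ext}. Together with Theorem~\ref{Th:Known}(iv), this gives a complete classification.

\begin{corollary}\label{Cor:Iff}
For every $\gamma\in(0,1]$ and every $f$ satisfying \eqref{Eq:f}, the following are equivalent: the saddle-shaped solution in $\R^{2m}$ is stable; it is a global minimizer; $2m\geq8$.
\end{corollary}

For $\gamma\in[1/2,1)$, Savin \cite{Savin1,Savin2} proved that global minimizers are one-dimensional when $n\leq7$. Theorem~\ref{Th:Min} shows that this bound on $n$ is sharp.

The main ingredient is a comparison principle. Fix $M>\max|f'|$ and set
\begin{equation}\label{Eq:gK}
g(v):=v+\frac{f(v)}{M},\qquad \K:=M\big(M+\fl\big)^{-1},
\end{equation}
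so that \eqref{Eq:AC} becomes $u=\K g(u)$. By a \emph{cutoff} we mean a radial function $\chi\in C_c^\infty(\R^{2m})$, nonincreasing in $r$, with $0\leq\chi\leq1$.

\begin{proposition}\label{Prop:Comp}
Let $2m\geq8$, let $u$ be the saddle-shaped solution, and let $\chi$ be a cutoff. If $v\colon\R^{2m}\to[-1,1]$ is measurable and
$$
v\leq\chi\,\K g(v)+(1-\chi)u\quad\text{a.e.},
$$
then $v\leq u$ a.e.
\end{proposition}

To prove it, we split the maximal solution of the corresponding equation into odd and even parts, and show that they are monotone in $\ocal$, in opposite senses. Such a splitting, its monotonicity, and the idea of combining them with a conservation law appear, for $-\Delta u=u-u^3$, in the work of Lee and Sarnataro \cite{LS}, which is the closest to ours. Two things are new here. First, the even part has compact support, so no asymptotic analysis is needed. Second, we use the divergence-free field
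\begin{equation}\label{Eq:X}
X:=\frac{(s^2x',\,-t^2x'')}{r^{m+2}} .
\end{equation}
When $m\geq4$, its commutator with the heat semigroup has a sign on pairs of such monotone functions. Since $\K$ is an average of heat operators, all values of $\gamma$ are treated at once. The field $X$ is parallel to the gradient of $s^4-t^4$, the function used by De Philippis and Paolini \cite{DPP} to prove that $\ccal$ minimizes area.

Our second main result concerns the fractional version of De Giorgi's conjecture. It asks whether a bounded solution of \eqref{Eq:AC} with $\partial_{x_n}u>0$ must be one-dimensional, that is, a function of a single Euclidean variable. For $\gamma=1$ and $n\geq9$, del Pino, Kowalczyk and Wei \cite{dPKW} showed that the answer is negative. A counterexample for $\gamma\in(1/2,1)$ and $n\geq9$ was announced by Chan, Liu and Wei \cite{CLW}. One in $\R^8$, for small $\gamma$, has been announced by Gui, Qian, Wei and Zhao \cite{GQWZ}. We cover the whole range of $\gamma$.

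\begin{theorem}\label{Th:DG}
Let $\gamma\in(0,1]$, let $f$ satisfy \eqref{Eq:f}, and let $2m\geq8$. For every $\delta\in(0,u_0(1))$ there is a solution $v=v(x,h)$ of \eqref{Eq:AC} in $\R^{2m}\times\R$, doubly radial in $x$, such that
$$
|v|<1,\qquad \partial_hv>0,\qquad v(x^*,-h)=-v(x,h),\qquad v(0,1)=\delta,
$$
and $v$ is not one-dimensional. Consequently, the fractional De Giorgi conjecture fails for every $n\geq9$ and every $\gamma\in(0,1)$.
\end{theorem}

The idea that a symmetric minimizer generates a monotone solution in one more dimension is due to Jerison and Monneau \cite{JM}, in the local case. We implement it by a fixed point argument based on Proposition~\ref{Prop:Comp}. We do not identify the limits of $v$ as $h\to\pm\infty$. In particular, we do not claim that they equal $\pm1$, as they do in \cite{dPKW}.

Finally, for $\gamma<1/2$ the blow-down of $u$ gives information on the fractional perimeter
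$$
\Per_{2\gamma}(F,\Omega):=\frac12\iint_{\R^{2n}\setminus(\Omega^c)^2}\frac{|\mathbf 1_F(x)-\mathbf 1_F(y)|}{|x-y|^{n+2\gamma}}\d x\d y .
$$

\begin{corollary}\label{Cor:Cone}
Let $\gamma\in(0,1/2)$ and $2m\geq8$. Then $\Per_{2\gamma}(\ocal,B)\leq\Per_{2\gamma}(F,B)$ for every ball $B\subset\R^{2m}$ and every measurable set $F$ that agrees with $\ocal$ outside $B$.
\end{corollary}

In $\R^8$ this is already known, by calibration arguments. It was proved by Novaga and Paolini \cite{NP} for $\gamma$ close to $1/2$, and by del Pino and Wei \cite{dPW} for all $\gamma\in(0,1/2)$. The stability of the cone for all $2m\geq8$ is contained in \cite{GQWZ}.

Section~\ref{Sec:Classes} introduces two classes of monotone functions and proves their invariance properties. Section~\ref{Sec:Comm} contains the commutator inequality, and Section~\ref{Sec:Comp} the proof of Proposition~\ref{Prop:Comp}. Theorem~\ref{Th:Min} and its corollaries are proved in Section~\ref{Sec:Min}, and Theorem~\ref{Th:DG} in Section~\ref{Sec:DG}. From now on, $m\geq4$ and $u$ denotes the saddle-shaped solution.

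\section{The resolvent and two classes of monotone functions}\label{Sec:Classes}

In this section we show that $\K$ and $g$ respect certain monotonicity properties of doubly radial functions. We begin with some standard facts about these two maps.

By \eqref{Eq:f} and \eqref{Eq:gK}, $g$ is an odd bijection of $[-1,1]$ with $g'>0$. Moreover, $g'$ is decreasing on $[0,1]$, and $g'(\pm1)<1$.

The function $\lambda\mapsto M/(M+\lambda^\gamma)$ is completely monotone, equals $1$ at the origin, and vanishes at infinity. By Bernstein's theorem (see \cite{SSV}) it is the Laplace transform of a probability measure $\mu$ on $(0,\infty)$. Hence
\begin{equation}\label{Eq:Sub}
\K=\int_0^\infty e^{\tau\Delta}\d\mu(\tau),
\end{equation}
with $\mu$ independent of the dimension. Thus $\K$ is the convolution with a positive radial kernel of integral one. On functions that do not depend on one of the variables, it acts as the corresponding operator in one dimension less. A function $v\colon\R^n\to[-1,1]$ solves \eqref{Eq:AC} if and only if $v=\K g(v)$.

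Regarding regularity, fix an irrational number $\epsilon\in(0,\min\{\alpha,\gamma\})$. Then
$$
\int_0^\infty\tau^{-\epsilon/2}\d\mu(\tau)=\frac1{\Gamma(\epsilon/2)}\int_0^\infty\frac{M\lambda^{\epsilon/2-1}}{M+\lambda^\gamma}\d\lambda<\infty .
$$
The usual H\"older estimates for $e^{\tau\Delta}$ show that $\K$ is bounded from $L^\infty(\R^n)$ to $C^\epsilon(\R^n)$, and from $C^{j\epsilon}(\R^n)$ to $C^{(j+1)\epsilon}(\R^n)$ for every integer $j\geq1$. By bootstrapping, every solution of $v=\K g(v)$ has bounded and H\"older continuous derivatives up to order two. The same then holds for every solution of $v=\chi\K g(v)+(1-\chi)u$.

Let $C^1_b$ be the space of bounded $C^1$ functions on $\R^{2m}$ with bounded gradient. For a doubly radial $\phi\in C^1_b$ we define, in $\{st>0\}$,
$$
\D\phi:=\phi_s+\phi_t,\qquad \Rot\phi:=t\phi_s-s\phi_t .
$$
Conversely,
\begin{equation}\label{Eq:Inv}
\phi_s=\frac{s\D\phi+\Rot\phi}{s+t},\qquad \phi_t=\frac{t\D\phi-\Rot\phi}{s+t}.
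\end{equation}
Note that $\D$ preserves parity, while $\Rot$ exchanges even and odd functions.

\begin{definition}
Let $\phi\in C^1_b$ be doubly radial and nonnegative in $\ocal$. We write
\begin{itemize}
\item $\phi\in\Modd$ if $\phi$ is odd, and $\D\phi\geq0$ and $\Rot\phi\geq0$ in $\ocal_0$;
\item $\phi\in\Meven$ if $\phi$ is even, and $\D\phi\leq0$ and $\Rot\phi\leq0$ in $\ocal_0$.
\end{itemize}
\end{definition}

These conditions express monotonicity along segments and circular arcs of the $(s,t)$-plane. They are therefore preserved under pointwise limits, provided the limit belongs to $C^1_b$. By Theorem~\ref{Th:Known}(ii) we have $u_s>0>u_t$ in $\ocal_0$, and $u\in\Modd$.

\begin{lemma}\label{Lem:Heat}
The operators $e^{\tau\Delta}$ and $\K$ map $\Modd$ into $\Modd$, and $\Meven$ into $\Meven$. Moreover, if $\phi\in C^1_b$ is doubly radial, odd, and nonnegative in $\ocal$, then so are $e^{\tau\Delta}\phi$ and $\K\phi$.
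\end{lemma}

\begin{proof}
By \eqref{Eq:Sub} it suffices to consider $e^{\tau\Delta}$.

\textbf{Step 1.} We use the following maximum principle. Let $U$ be either $\ocal_0$ or $\{st>0\}$. Let $\psi(x,\tau)$ be continuous in $(\overline U\cap\{st>0\})\times[0,\infty)$ and smooth in $U\times(0,\infty)$, with $|\psi|\leq C(1+r)$. Assume that $(\partial_\tau-\Delta+c)\psi\geq0$ for some function $c\geq0$, and that $\psi\geq0$ at $\tau=0$ and on $\partial U\cap\{st>0\}$. Then $\psi\geq0$.

Indeed, $\beta:=s^{2-m}+t^{2-m}+r^2+(4m+1)\tau$ is positive and satisfies $(\partial_\tau-\Delta)\beta=1$. For $\eta>0$, the function $\psi+\eta\beta$ tends to $+\infty$ near $\{st=0\}$ and as $r\to\infty$. If it took a negative value for some $\tau\leq\tau_0$, it would attain a negative minimum at a point of $U\times(0,\tau_0]$. This contradicts $(\partial_\tau-\Delta+c)(\psi+\eta\beta)\geq\eta$. Now let $\eta\to0$.

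\textbf{Step 2.} Let $\phi\in C^1_b$ be doubly radial and either even or odd. Then $\Phi:=e^{\tau\Delta}\phi$ has the same symmetries, and $\nabla\Phi$ is bounded and continuous up to $\tau=0$. In $\{st>0\}$ we have $\Delta=\partial_{ss}+\partial_{tt}+(m-1)(s^{-1}\partial_s+t^{-1}\partial_t)$, and so
$$
(\partial_\tau-\Delta)\Phi_s=-\frac{m-1}{s^2}\,\Phi_s,\qquad
(\partial_\tau-\Delta)\Phi_t=-\frac{m-1}{t^2}\,\Phi_t .
$$
From these equations and \eqref{Eq:Inv} we obtain
\begin{align}
\Big(\partial_\tau-\Delta+\frac{m-1}{s^2}+\frac{m-1}{t^2}\Big)\Rot\Phi&=0,\label{Eq:R}\\
\Big(\partial_\tau-\Delta+\frac{m-1}{st}\Big)\D\Phi&=\frac{m-1}{s^2t^2}\,(s-t)\,\Rot\Phi.\label{Eq:D}
\end{align}

If $\phi$ is odd and nonnegative in $\ocal$, then $\Phi$ vanishes on $\ccal$, and Step~1 in $\ocal_0$ gives $\Phi\geq0$ in $\ocal$. This proves the last assertion of the lemma.

Let $\phi\in\Modd$. Then $\Rot\phi$ is even, hence nonnegative in all of $\{st>0\}$. By \eqref{Eq:R} and Step~1 in $\{st>0\}$, we get $\Rot\Phi\geq0$. The function $\D\Phi$ is odd, so it vanishes on $\ccal$. By \eqref{Eq:D} and Step~1 in $\ocal_0$, it is nonnegative in $\ocal_0$.

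Let $\phi\in\Meven$. Clearly $\Phi\geq0$. Now $\Rot\Phi$ is odd, so \eqref{Eq:R} and Step~1 in $\ocal_0$ give $\Rot\Phi\leq0$ in $\ocal_0$. By oddness, $(s-t)\Rot\Phi\leq0$ in all of $\{st>0\}$. Since $\D\phi$ is even, it is nonpositive in $\{st>0\}$. By \eqref{Eq:D} and Step~1 in $\{st>0\}$, we conclude that $\D\Phi\leq0$.
\end{proof}

The concavity of $f$ enters through the next lemma.

\begin{lemma}\label{Lem:g}
Let $w=p+q$, with $p\in\Modd$, $q\in\Meven$ and $|w|\leq1$. Then the odd and even parts of $g(w)$ are
\begin{equation}\label{Eq:PQ}
P=\frac{g(p+q)+g(p-q)}2,\qquad Q=\frac{g(p+q)-g(p-q)}2 .
\end{equation}
They satisfy $P\in\Modd$, $Q\in\Meven$, and $P\leq g(p)$ in $\ocal$.
\end{lemma}

\begin{proof}
Formula \eqref{Eq:PQ} follows from $w(x^*)=-(p-q)(x)$ and the oddness of $g$. In $\ocal$ we have $|p-q|\leq p+q\leq1$. Hence $P\geq0$ and $Q\geq0$ there, and
$$
A:=\frac{g'(p-q)+g'(p+q)}2\geq0,\qquad B:=\frac{g'(p-q)-g'(p+q)}2\geq0 .
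$$
Since $\nabla P=A\nabla p-B\nabla q$ and $\nabla Q=A\nabla q-B\nabla p$, the four required inequalities for $\D$ and $\Rot$ follow. Finally, at any point of $\ocal$ the function $\sigma\mapsto g(p+\sigma)+g(p-\sigma)$ is nonincreasing on $[0,q]$. This gives $P\leq g(p)$.
\end{proof}

\section{A commutator inequality}\label{Sec:Comm}

This section contains the step in which the condition $m\geq4$ is essential. We write the field \eqref{Eq:X} as $X=r^{-m-2}\,Y$, with $Y:=(s^2x',-t^2x'')$. Since
$$
\dv Y=(m+2)(s^2-t^2)\qquad\text{and}\qquad x\cdot Y=r^2(s^2-t^2),
$$
we have $\dv X=0$ away from the origin. Moreover, $|X|\leq r^{1-m}$ and $|DX|\leq Cr^{-m}$. Hence $X\in W^{1,1}_{\rm loc}(\R^{2m})$, and $\dv X=0$ in the sense of distributions in $\R^{2m}$.

We abbreviate $X\phi:=X\cdot\nabla\phi$, $Y\phi:=Y\cdot\nabla\phi$ and $N\phi:=x\cdot\nabla\phi$. For doubly radial $\phi$, \eqref{Eq:Inv} gives
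\begin{align*}
N\phi&=s\phi_s+t\phi_t=\frac{r^2\,\D\phi+(s-t)\,\Rot\phi}{s+t},\\
Y\phi&=s^3\phi_s-t^3\phi_t=\frac{(s^4-t^4)\,\D\phi+(s^3+t^3)\,\Rot\phi}{s+t}.
\end{align*}
Therefore, in $\ocal_0$,
\begin{equation}\label{Eq:Signs}
\begin{aligned}
N\phi,\ Y\phi,\ X\phi&\geq0\quad\text{if }\phi\in\Modd,\\
N\phi,\ Y\phi,\ X\phi&\leq0\quad\text{if }\phi\in\Meven .
\end{aligned}
\end{equation}
The operator $N$ preserves parity, while $X$ and $Y$ reverse it.

\begin{lemma}\label{Lem:Strain}
For doubly radial $a,b\in C^1_b$, set
$$
S(a,b):=\sum_{i,j=1}^{2m}(\partial_iX_j+\partial_jX_i)\,\partial_ia\,\partial_jb .
$$
Then, in $\{st>0\}$,
\begin{equation}\label{Eq:Strain}
S(a,b)=-\frac{6(s^2-t^2)\,Na\,Nb+(m-4)\,(Na\,Yb+Ya\,Nb)}{r^{m+4}} .
\end{equation}
In particular, $S(a,b)\geq0$ a.e.\ in $\R^{2m}$ if $a\in\Meven$ and $b\in\Modd$.
\end{lemma}

\begin{proof}
The components of $X$ in the directions $\nabla s$ and $\nabla t$ are $r^{-m-2}s^3$ and $-r^{-m-2}t^3$. Differentiating them, we find
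$$
r^{m+4}S(a,b)=6r^2\,(s^2a_sb_s-t^2a_tb_t)-(m+2)(Na\,Yb+Ya\,Nb).
$$
Let $N'\phi:=s\phi_s-t\phi_t$. One checks directly that
$$
2(s^2a_sb_s-t^2a_tb_t)=Na\,N'b+N'a\,Nb,\qquad r^2N'\phi=2Y\phi-(s^2-t^2)N\phi .
$$
Consequently,
$$
6r^2\,(s^2a_sb_s-t^2a_tb_t)=6(Na\,Yb+Ya\,Nb)-6(s^2-t^2)Na\,Nb,
$$
and \eqref{Eq:Strain} follows.

If $a\in\Meven$ and $b\in\Modd$, then \eqref{Eq:Signs} and $m\geq4$ show that $S(a,b)\geq0$ in $\ocal_0$. In this case the right-hand side of \eqref{Eq:Strain} is even, so the inequality holds a.e.
\end{proof}

We now pass from this pointwise inequality to a nonlocal one.

\begin{proposition}\label{Prop:Comm}
Let $P\in\Modd$, and let $Q\in\Meven$ have compact support. Then
$$
\int_{\R^{2m}}Q\,X(\K P)\d x\ \geq\ \int_{\R^{2m}}(\K Q)\,XP\d x .
$$
\end{proposition}

\begin{proof}
Fix $\tau>0$. For $\sigma\in[0,\tau]$, set
$$
a:=e^{(\tau-\sigma)\Delta}Q,\qquad b:=e^{\sigma\Delta}P,\qquad J(\sigma):=\int a\,Xb\d x .
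$$
We have $|a|\leq Ce^{-r}$ and $|\nabla b|\leq C$ uniformly in $\sigma$, so $J$ is continuous on $[0,\tau]$. For $0<\sigma<\tau$, the function $a$ is in the Schwartz class and $b$ has bounded derivatives of all orders. We may thus differentiate under the integral sign and integrate by parts. Using $\dv X=0$ twice, we get
\begin{align*}
J'(\sigma)&=\int\big(-\Delta a\,Xb+a\,X(\Delta b)\big)\d x=-\int\big(\Delta a\,Xb+\Delta b\,Xa\big)\d x\\
&=\int\big(\nabla a\cdot\nabla(Xb)+\nabla b\cdot\nabla(Xa)\big)\d x\\
&=\int\big(S(a,b)+X(\nabla a\cdot\nabla b)\big)\d x=\int S(a,b)\d x .
\end{align*}
By Lemma~\ref{Lem:Heat}, $a\in\Meven$ and $b\in\Modd$. Hence $J'\geq0$ by Lemma~\ref{Lem:Strain}, and so
$$
\int Q\,X(e^{\tau\Delta}P)\d x=J(\tau)\geq J(0)=\int(e^{\tau\Delta}Q)\,XP\d x .
$$
Both integrands are nonnegative, by \eqref{Eq:Signs} and parity. Both integrals are bounded uniformly in $\tau$, since $X\in L^1+L^\infty$. We conclude by integrating with respect to $\mu$.
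\end{proof}

\section{A comparison principle for the saddle-shaped solution}\label{Sec:Comp}

Here we combine the two previous sections to prove Proposition~\ref{Prop:Comp}.

\begin{proof}[Proof of Proposition~\ref{Prop:Comp}]
For measurable $w\colon\R^{2m}\to[-1,1]$, define
$$
Tw:=\chi\,\K g(w)+(1-\chi)u .
$$
The map $T$ preserves order, $|Tw|\leq1$, and $Tu=u$. Set $w_0\equiv1$ and $w_{j+1}:=Tw_j$. Then $w_j$ decreases pointwise to a function $w\geq u$ with $w=Tw$. By Section~\ref{Sec:Classes}, $w\in C^1_b$. If $v\leq Tv$ a.e., induction gives $v\leq w_j$ a.e.\ for all $j$. It is therefore enough to prove that $w=u$.

\textbf{Step 1.} We claim that $w$ belongs to the set
$$
\mathcal A:=\big\{p+q\ :\ p\in\Modd,\ q\in\Meven,\ |p+q|\leq1,\ p\leq u\text{ in }\ocal\big\}.
$$
Since $w_0\in\mathcal A$ and $w\in C^1_b$, it suffices to show that $T\mathcal A\subset\mathcal A$.

Let $p+q\in\mathcal A$, and let $P$ and $Q$ be given by \eqref{Eq:PQ}. By Lemmas~\ref{Lem:g} and~\ref{Lem:Heat}, $\K P\in\Modd$ and $\K Q\in\Meven$. Moreover, $P\leq g(p)\leq g(u)$ in $\ocal$. Thus the last assertion of Lemma~\ref{Lem:Heat} gives
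\begin{equation}\label{Eq:Z}
Z:=u-\K P=\K\big(g(u)-P\big)\geq0\quad\text{in }\ocal .
\end{equation}
The odd and even parts of $T(p+q)$ are
$$
\tilde p=\chi\K P+(1-\chi)u=u-\chi Z,\qquad \tilde q=\chi\K Q .
$$
Since $\chi$ is a cutoff, $\D\chi\leq0$ and $\Rot\chi=0$. It follows at once that $\tilde q\in\Meven$. In $\ocal_0$ we have $0\leq\tilde p\leq u$ and
\begin{align*}
\D\tilde p&=\chi\,\D(\K P)+(1-\chi)\D u-Z\,\D\chi\geq0,\\
\Rot\tilde p&=\chi\,\Rot(\K P)+(1-\chi)\Rot u\geq0 .
\end{align*}
This proves the claim.

\textbf{Step 2.} Write $w=p+q$ as in Step~1, with the corresponding $P$, $Q$ and $Z$. The equation $w=Tw$ reads
\begin{equation}\label{Eq:System}
p=\K P+(1-\chi)Z,\qquad q=\chi\,\K Q .
\end{equation}
In particular $q$ has compact support, and by \eqref{Eq:PQ} so does $Q$.

Let $\Psi$ be a primitive of $g$. The function $\frac12\big(\Psi(p+q)-\Psi(p-q)\big)$ is $C^1$ and compactly supported, and its gradient is $Q\nabla p+P\nabla q$. Since $\dv X=0$,
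$$
0=\int\big(Q\,Xp+P\,Xq\big)\d x=\int\big(Q\,Xp-q\,XP\big)\d x .
$$
We insert \eqref{Eq:System} and integrate by parts in the term containing $Z$. This gives
\begin{equation}\label{Eq:Three}
\begin{aligned}
0={}&\int\big(Q\,X(\K P)-(\K Q)\,XP\big)\d x\\
&+\int(1-\chi)\,Z\,(-XQ)\d x+\int(1-\chi)\,(\K Q)\,XP\d x .
\end{aligned}
\end{equation}
The first integral is nonnegative by Proposition~\ref{Prop:Comm}. The second and third integrands are even, and they are nonnegative in $\ocal_0$ by \eqref{Eq:Signs} and \eqref{Eq:Z}. Hence all three integrals in \eqref{Eq:Three} vanish.

Outside $\supp\chi$ we have $w=u$ and $P=g(u)$. Therefore
$$
XP=g'(u)\,r^{-m-2}\,(s^3u_s-t^3u_t)>0\quad\text{in }\ocal_0\setminus\supp\chi .
$$
Since the third integral vanishes, $\K Q=0$ in this nonempty open set. But $Q\geq0$ and the kernel of $\K$ is positive, so $Q\equiv0$. By \eqref{Eq:System}, $q\equiv0$. Thus $w-u$ is odd and nonnegative in all of $\R^{2m}$, which means that $w=u$.
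\end{proof}

\section{Minimality of the saddle-shaped solution and of the Simons cone}\label{Sec:Min}

We first deduce uniqueness for the Dirichlet problem from the comparison principle. Minimality then follows by the direct method.

\begin{proof}[Proof of Theorem~\ref{Th:Min}]
(i) Let $\xi:=v-u\in H^\gamma_\Omega$. Subtracting the equations for $v$ and $u$, we have
\begin{equation}\label{Eq:Weak}
\langle\xi,\zeta\rangle+M\int\xi\zeta\d x=M\int\big(g(v)-g(u)\big)\zeta\d x\quad\text{for all }\zeta\in H^\gamma_\Omega .
\end{equation}
Set $\hat v:=\max\{v,u\}$ and $F:=g(\hat v)-g(u)$. Then $F$ is bounded, nonnegative, and vanishes outside $\Omega$. Hence $\K F$ is a nonnegative function in $H^\gamma(\R^{2m})$, and $(M+\fl)\K F=MF$.

Let $\psi:=\xi-\K F$. Its positive part $\psi_+$ belongs to $H^\gamma_\Omega$, and \eqref{Eq:Weak} gives
$$
\langle\psi,\psi_+\rangle+M\int\psi_+^2\d x=M\int\big(g(v)-g(\hat v)\big)\psi_+\d x\leq0 .
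$$
Since $\langle\psi,\psi_+\rangle\geq0$, we obtain $\xi\leq\K F$. Now take a cutoff $\chi$ equal to $1$ in $\Omega$. Then
$$
\hat v=u+\xi_+\leq u+\chi\K F=\chi\K g(\hat v)+(1-\chi)u .
$$
By Proposition~\ref{Prop:Comp}, $v\leq\hat v\leq u$. The same argument applies to $-v(x^*)$ in the reflected domain, and it yields $v\geq u$.

(ii) Since $u$ solves \eqref{Eq:AC}, for every $\xi\in H^\gamma_\Omega$ we have
\begin{equation}\label{Eq:Diff}
\ecal(u+\xi,\Omega)-\ecal(u,\Omega)=\frac12\langle\xi,\xi\rangle+\int_\Omega\big(G(u+\xi)-G(u)+f(u)\xi\big)\d x .
\end{equation}
The potential $G$ is $C^1$ on $\R$, and both $G$ and $G'$ are bounded. By the Poincar\'e inequality and the compactness of $H^\gamma_\Omega\subset L^2(\Omega)$, the functional \eqref{Eq:Diff} attains its minimum.

Let $v=u+\xi$ be any minimizer. The truncation $\tilde v:=\max\{-1,\min\{v,1\}\}$ is admissible and does not have larger energy, so it is also a minimizer. It is therefore a weak solution in $\Omega$, and (i) gives $\tilde v=u$. Since $|u|<1$, this forces $v=u$.
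\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Iff}]
If $2m\geq8$, then $u$ is a global minimizer by Theorem~\ref{Th:Min}. In any dimension, minimality implies stability, as one sees by expanding \eqref{Eq:Diff} to second order. Finally, stability implies $2m\geq8$ by Theorem~\ref{Th:Known}(iv).
\end{proof}

\begin{remark}\label{Rem:Ext}
For $\gamma<1$, minimality and stability are formulated in \cite{FS} through the extension of Caffarelli and Silvestre \cite{CS}. Perturb the extension of $u$ by a function $\Xi(x,\lambda)$ with compact support in $\overline{\R^{2m+1}_+}$ and trace $\xi$. The change in the extended energy is the right-hand side of \eqref{Eq:Diff}, with $\langle\xi,\xi\rangle$ replaced by $d_\gamma\int\lambda^{1-2\gamma}|\nabla\Xi|^2$, where $d_\gamma$ is the normalizing constant of the extension. By the trace inequality, the latter quantity is at least $\langle\xi,\xi\rangle$. Hence, for $2m\geq8$, $u$ is also a stable global minimizer in the sense of \cite{FS}.
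\end{remark}

\begin{proof}[Proof of Corollary~\ref{Cor:Cone}]
We may assume that $\Per_{2\gamma}(F,B)<\infty$. Write
$$
\mathcal I(v):=\frac{c_{2m,\gamma}}4\iint_{\R^{4m}\setminus(B^c)^2}\frac{|v(x)-v(y)|^2}{|x-y|^{2m+2\gamma}}\d x\d y,\qquad \sigma_F:=\mathbf 1_F-\mathbf 1_{F^c},
$$
so that $\mathcal I(\sigma_F)=2c_{2m,\gamma}\Per_{2\gamma}(F,B)$. By Theorem~\ref{Th:Min} and scaling, $u_j(x):=u(jx)$ minimizes $\mathcal I(v)+j^{2\gamma}\int_BG(v)$ with its own exterior values. By Theorem~\ref{Th:Known}(iii), $u_j\to\sigma_\ocal$ a.e.

Let $v_j$ be equal to $\sigma_F$ in $B$ and to $u_j$ outside $B$. Since $\gamma<1/2$, the kernel $|x-y|^{-2m-2\gamma}$ is integrable on $B\times B^c$. Thus $v_j$ is an admissible competitor, and $\mathcal I(v_j)\to\mathcal I(\sigma_F)$ by dominated convergence. As $G\geq0$ and $G(\pm1)=0$, minimality gives $\mathcal I(u_j)\leq\mathcal I(v_j)$. Fatou's lemma now yields $\mathcal I(\sigma_\ocal)\leq\mathcal I(\sigma_F)$.
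\end{proof}

\section{Monotone solutions in dimensions $n\geq9$}\label{Sec:DG}

In this section we prove Theorem~\ref{Th:DG}. Points of $\R^{2m+1}$ are denoted by $(x,h)$, and $\K$ acts in all the variables of the function to which it is applied.

Let $\mathcal S$ be the set of continuous functions $v\colon\R^{2m+1}\to[-1,1]$ that are doubly radial in $x$, nondecreasing in $h$, and satisfy $v(x^*,-h)=-v(x,h)$. Given a cutoff $\chi=\chi(x)$ and $\theta\in[0,1]$, define
$$
T_\theta v:=\chi\,\K g(v)+(1-\chi)\big((1-\theta)\,u(x)+\theta\,u_0(h)\big).
$$
Then $T_\theta$ maps $\mathcal S$ into itself. We first examine the two extreme values of $\theta$.

\begin{lemma}\label{Lem:Ends}
Let $v\in\mathcal S$.
\begin{enumerate}[label=(\roman*)]
\item If $v=T_0v$, then $v(x,h)\leq u(x)$.
\item If $v=T_1v$, then $v(x,h)\geq u_0(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar v(x):=\lim_{h\to+\infty}v(x,h)$.

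(i) By dominated convergence, $\bar v=\chi\K g(\bar v)+(1-\chi)u$ in $\R^{2m}$. Hence $v\leq\bar v\leq u$, by Proposition~\ref{Prop:Comp} and continuity.

(ii) We apply the sliding method twice.

\textbf{Step 1.} We show that $\bar v\equiv1$. We have $\bar v=\chi\K g(\bar v)+1-\chi$. Thus $\bar v$ is continuous, $\bar v=1$ outside $\supp\chi$, and $\bar v>-1$ because the kernel of $\K$ is positive. For $\tau\in\R$, let $\ell_\tau(x):=u_0(x_1-\tau)$. Since $\ell_\tau=\K g(\ell_\tau)$,
$$
\bar v-\ell_\tau=\chi\,\K\big(g(\bar v)-g(\ell_\tau)\big)+(1-\chi)(1-\ell_\tau).
$$
Hence, if $\bar v\geq\ell_\tau$ everywhere, then $\bar v>\ell_\tau$ everywhere. The inequality $\bar v\geq\ell_\tau$ needs to be checked only on the compact set $\supp\chi$. So the set of $\tau$ for which it holds is open and closed, and it contains all large $\tau$. It is therefore all of $\R$. Letting $\tau\to-\infty$ we get $\bar v\equiv1$.

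Since $v=u_0(h)$ for $x\notin\supp\chi$, Dini's theorem shows that $v\to1$ as $h\to+\infty$, uniformly in $x$.

\textbf{Step 2.} Choose $\eta,\kappa\in(0,1)$ such that $g'\leq\kappa$ on $[-1,-1+\eta]\cup[1-\eta,1]$. Then choose $L>0$ such that $v\geq1-\eta$ for $h\geq L$ and $u_0(-L)\leq-1+\eta$. For $\tau>0$, let $u_0^\tau(h):=u_0(h-\tau)$ and $W_\tau:=v-u_0^\tau$. We have
\begin{equation}\label{Eq:Slide}
W_\tau=\chi\,\K\big(g(v)-g(u_0^\tau)\big)+(1-\chi)(u_0-u_0^\tau),
\end{equation}
and $u_0-u_0^\tau>0$. In particular, $W_\tau>0$ for $x\notin\supp\chi$.

We claim that if $W_\tau\geq0$ on the compact set $\Sigma:=\supp\chi\times[-L,L]$, then $W_\tau>0$ everywhere. Indeed, at a point where $W_\tau<0$ we have $|h|>L$. At such a point $v$ and $u_0^\tau$ both lie in $[1-\eta,1]$, or both lie in $[-1,-1+\eta]$. Setting $\omega:=\sup\max\{-W_\tau,0\}$, we deduce that $g(v)-g(u_0^\tau)\geq-\kappa\omega$ everywhere. By \eqref{Eq:Slide}, $\omega\leq\kappa\omega$, and so $W_\tau\geq0$. Using \eqref{Eq:Slide} again, together with the positivity of the kernel, we get $W_\tau>0$.

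By the claim, the set $\{\tau>0: W_\tau\geq0\text{ on }\Sigma\}$ is open and closed in $(0,\infty)$. It contains all large $\tau$, because $v=T_1v$ implies $v>-1$. Hence $W_\tau>0$ everywhere for all $\tau>0$, and we conclude by letting $\tau\to0$.
\end{proof}

With this lemma we can prescribe the value of a solution at the point $(0,1)$.

\begin{proof}[Proof of Theorem~\ref{Th:DG}]
\textbf{Step 1.} Fix $R>0$ and a cutoff $\chi$ equal to $1$ in $B_R\subset\R^{2m}$. Let $\Pi$ be the nearest-point projection of $\R$ onto $[0,1]$, and consider the map
$$
(v,\theta)\longmapsto\big(T_\theta v,\ \Pi(\theta+\delta-v(0,1))\big)
$$
from $\mathcal S\times[0,1]$ into itself. With the topology of locally uniform convergence, $\mathcal S$ is a nonempty closed convex subset of $C(\R^{2m+1})$. The map is continuous, by dominated convergence. Its image is relatively compact, since $\K$ is bounded from $L^\infty$ to $C^\epsilon$. By the Schauder--Tychonoff theorem, it has a fixed point $(v_R,\theta_R)$.

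If $v_R(0,1)>\delta$, then $\theta_R=0$, and Lemma~\ref{Lem:Ends}(i) gives $v_R(0,1)\leq u(0)=0$, a contradiction. If $v_R(0,1)<\delta$, then $\theta_R=1$, and Lemma~\ref{Lem:Ends}(ii) gives $v_R(0,1)\geq u_0(1)>\delta$, again a contradiction. Therefore $v_R(0,1)=\delta$.

\textbf{Step 2.} We have $v_R=\K g(v_R)$ in $B_R\times\R$, with a $C^\epsilon$ bound there that does not depend on $R$. Along a sequence $R\to\infty$, $v_R$ converges locally uniformly to some $v\in\mathcal S$ with $v=\K g(v)$ and $v(0,1)=\delta$. Thus $v$ is a classical solution of \eqref{Eq:AC} in $\R^{2m+1}$.

By symmetry $v(0,0)=0$, so the nonnegative function $\partial_hv$ is not identically zero. Since $\partial_hv=\K\big(g'(v)\,\partial_hv\big)$, we obtain $\partial_hv>0$ everywhere. This also gives $|v|<1$.

\textbf{Step 3.} Suppose that $v$ is one-dimensional. Since $\nabla_xv(0,0)=0$ and $\partial_hv(0,0)>0$, it must depend only on $h$. It is then an increasing solution in $\R$ with $v(-h)=-v(h)$. Its limit $l\in[\delta,1]$ at $+\infty$ satisfies $l=g(l)$, and so $l=1$. By the uniqueness of the layer solution, $v=u_0$. This contradicts $v(0,1)=\delta<u_0(1)$.

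Taking $m=4$ gives a counterexample to the conjecture in $\R^9$. Regarded as a function of $n>9$ variables, it is a counterexample in $\R^n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Cabre} X. Cabr\'e, \emph{Uniqueness and stability of saddle-shaped solutions to the Allen--Cahn equation}, J. Math. Pures Appl. 98 (2012), 239--256.

\bibitem{CabreSire} X. Cabr\'e and Y. Sire, \emph{Nonlinear equations for fractional Laplacians II: existence, uniqueness, and qualitative properties of solutions}, Trans. Amer. Math. Soc. 367 (2015), 911--941.

\bibitem{CabreTerraI} X. Cabr\'e and J. Terra, \emph{Saddle-shaped solutions of bistable diffusion equations in all of $\R^{2m}$}, J. Eur. Math. Soc. 11 (2009), 819--843.

\bibitem{CabreTerraII} X. Cabr\'e and J. Terra, \emph{Qualitative properties of saddle-shaped solutions to bistable diffusion equations}, Comm. Partial Differential Equations 35 (2010), 1923--1957.

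\bibitem{CS} L. Caffarelli and L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007), 1245--1260.

\bibitem{CLW} H. Chan, Y. Liu and J. Wei, arXiv:1711.03215 (2017); see the account of this announcement in \cite[Section 1]{FS}.

\bibitem{Cinti1} E. Cinti, \emph{Saddle-shaped solutions of bistable elliptic equations involving the half-Laplacian}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 12 (2013), 623--664.

\bibitem{Cinti2} E. Cinti, \emph{Saddle-shaped solutions for the fractional Allen--Cahn equation}, Discrete Contin. Dyn. Syst. Ser. S 11 (2018), 441--463.

\bibitem{DPP} G. De Philippis and E. Paolini, \emph{A short proof of the minimality of Simons cone}, Rend. Semin. Mat. Univ. Padova 121 (2009), 233--241.

\bibitem{dPKW} M. del Pino, M. Kowalczyk and J. Wei, \emph{On De Giorgi's conjecture in dimension $N\geq9$}, Ann. of Math. 174 (2011), 1485--1569.

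\bibitem{dPW} M. del Pino and J. Wei, \emph{Minimality of the Simons cone and entire minimal graphs for the fractional perimeter}, arXiv:2612.00928.

\bibitem{FS} J.-C. Felipe-Navarro and T. Sanz-Perela, \emph{Uniqueness and stability of the saddle-shaped solution to the fractional Allen--Cahn equation}, Rev. Mat. Iberoam. 36 (2020), 1887--1916.

\bibitem{GQWZ} C. Gui, Z. Qian, J. Wei and M. Zhao, \emph{Stability and exponent transitions for nonlocal Lawson cones}, arXiv:2612.03721.

\bibitem{JM} D. Jerison and R. Monneau, \emph{Towards a counter-example to a conjecture of De Giorgi in high dimensions}, Ann. Mat. Pura Appl. 183 (2004), 439--467.

\bibitem{LS} S. Lee and L. Sarnataro, \emph{A uniqueness theorem for Allen--Cahn global minimizers asymptotic to the Simons cone}, arXiv:2611.13435.

\bibitem{LWWmin} Y. Liu, K. Wang and J. Wei, \emph{Global minimizers of the Allen--Cahn equation in dimension $n\geq8$}, J. Math. Pures Appl. 108 (2017), 818--840.

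\bibitem{LWWstab} Y. Liu, K. Wang and J. Wei, \emph{Stability of the saddle solutions for the Allen--Cahn equation}, arXiv:2001.07356.

\bibitem{NP} M. Novaga and E. Paolini, \emph{Fractional minimality of the Simons cone for $s$ close to $1$}, arXiv:2611.32338.

\bibitem{Savin1} O. Savin, \emph{Rigidity of minimizers in nonlocal phase transitions}, Anal. PDE 11 (2018), 1881--1900.

\bibitem{Savin2} O. Savin, \emph{Rigidity of minimizers in nonlocal phase transitions II}, Anal. Theory Appl. 35 (2019), 1--27.

\bibitem{SSV} R. Schilling, R. Song and Z. Vondra\v cek, \emph{Bernstein functions: theory and applications}, 2nd ed., De Gruyter, Berlin, 2012.

\end{thebibliography}

\end{document}
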